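\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{fact}{Fact}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\dd}{{\rm d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Symmetries and periodic orbit spectra]
{Symmetries, reversing symmetries and periodic orbit spectra \\[1mm]
of polynomial automorphisms of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

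\begin{abstract}
Symmetries and reversing symmetries of a map force coincidences among the
sums of an observable along its periodic orbits. For polynomial automorphisms
of the plane with non-trivial dynamics, we prove the converse: apart from an
exponentially small fraction of the orbits, there are no other coincidences.
This gives the typical multiplicity in the action spectrum of every such
area-preserving map, and shows that the unmarked action spectrum determines the
map up to conjugacy and time reversal. The multiplier spectrum has the same
rigidity among hyperbolic maps with non-constant Lyapunov exponents.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cG={\rm GA}_2(\CC)$ be the group of polynomial automorphisms of the
plane. An element $h\in\cG$ is a \emph{symmetry} of $f\in\cG$ if
$hfh^{-1}=f$, and a \emph{reversor} if $hfh^{-1}=f^{-1}$. The symmetries form
a group $\cS(f)$, and together with the reversors they form a group $\cR(f)$.
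Baake and Roberts \cite{BR} described these groups by means of the amalgamated
product structure of $\cG$; see also \cite{Lamy,GM}. The interesting case is
that of a \emph{CR element}, a conjugate of a cyclically reduced word.
Equivalently, $\deg(f^n)$ grows like $d^n$ for an integer $d\ge 2$, the
\emph{dynamical degree} of $f$.

The main reason to study these groups is their effect on orbits, and one would
like to recognise them from that effect. Roberts and Vivaldi \cite{RV} found a
conjectural signature of reversibility in cycle statistics over finite fields.
Dujardin and Favre \cite{DF} proposed another one, in terms of curves with
infinitely many periodic points, and their conjecture was recently proved by
Gauthier and Zhang \cite{GZ}. The present paper concerns the classical
signature, the degeneracy of periodic orbit spectra.

Let $F_n(f)\subset\CC^2$ be the set of fixed points of $f^n$. It has about
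$d^n$ elements. To a polynomial $\varphi$, one attaches the orbit sums
\[
   S_n\varphi(z)\;=\;\varphi(z)+\varphi(fz)+\dots+\varphi(f^{n-1}z),
   \qquad z\in F_n(f).
\]
If $f$ preserves area and $\varphi$ is its generating function, these are the
\emph{actions} of the periodic orbits. An area-preserving symmetry, or a
reversor with Jacobian $-1$, maps each orbit to one with the same action. In
semiclassical theory, one assumes that a typical orbit of a chaotic system
shares its action with no other orbits. The resulting multiplicity, $2$ or $1$,
is what separates systems with and without time reversal in Berry's argument
\cite{Berry}. The assumption can fail badly, as it does for cat maps
\cite{Keating}. For the area-preserving H\'enon map, the pairing of orbits with
equal coordinate sums was studied by Endler and Gallas \cite{EG}. Accidental
coincidences can often be removed by a perturbation, but this says nothing
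about a given map.

A closely related question is whether a spectrum determines the map. Here, the
spectrum is \emph{unmarked}: one knows the values for each period, but not the
orbits that they belong to. For the multipliers of periodic orbits, Friedland
and Milnor \cite{FM} treated degrees $2$ and $3$. In analogy with McMullen's
theorem \cite{McM} for rational maps, Cantat and Dujardin \cite{CD2} proved
that the multiplier spectrum determines a H\'enon map up to finitely many
choices, and likewise a composition of H\'enon maps with given degrees and
Jacobians. They obtained uniqueness for a generic H\'enon map (compare
\cite{JX} in one variable) and left the general case as an open problem.

We show that both questions are governed by one principle. Our results for a
CR element $f$ are as follows.
\begin{itemize}
\item Let $\varphi$ be a polynomial that is not cohomologous to a constant.
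 For all $z\in F_n(f)$, with at most $d^{3n/4+o(n)}$ exceptions, every
 $w\in F_n(f)$ with $S_n\varphi(w)=S_n\varphi(z)$ is the image of $z$ under a
 symmetry or reversor of $f^n$. Similarly, coincidences between two maps of
 the same dynamical degree come from conjugacies
 [Theorem~\ref{sums}, Section~\ref{coinc}].
\item If $f$ preserves area, the typical multiplicity of an action is the index
 of $\langle f\rangle$ in an explicit subgroup of $\cR(f^n)$. In the absence of
 non-trivial symmetries, it is $2$ if $f$ has a reversor with Jacobian $-1$,
 and $1$ otherwise [Theorem~\ref{mult} and Corollary~\ref{berry},
 Section~\ref{action}].
\item Two area-preserving CR elements have the same action spectrum if and only
 if one is conjugate to the other by a map with Jacobian $1$, or to the inverse
 of the other by a map with Jacobian $-1$
 [Theorem~\ref{iso}, Section~\ref{action}].
\item If $f$ is hyperbolic and has two saddles with different Lyapunov
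 exponents, every hyperbolic $g$ with the same multiplier spectrum is conjugate
 to $f$ or to $f^{-1}$ [Theorem~\ref{multipliers}, Section~\ref{multsec}].
\end{itemize}
The first three statements hold without any assumption of genericity or
hyperbolicity. The last one settles the problem of \cite{CD2} only within the
stated class. Throughout, all complex periodic points are counted, also when
$f$ is real.

The proof starts from the fact that an equality of two orbit sums persists
under all field embeddings. The conjugates of the two orbits must therefore be
correlated. The correlation may be as weak as a power of $1/n$, but a
quantitative equidistribution theorem can still detect it. It places many pairs
of points from the two orbits on one hypersurface of moderate degree. A
counting argument then turns this hypersurface into the graph of a conjugacy.
Arithmetic equidistribution was applied to multipliers before, by Huguin
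\cite{Hug} and in \cite{CD1}, to compare average Lyapunov exponents. Here, it
is applied to correlations.

The paper is organised as follows. Section~\ref{setting} collects the algebraic
tools, and Section~\ref{averages} contains the equidistribution theorem. The
general result on coincidences is proved in Section~\ref{coinc}. It is applied
to actions in Section~\ref{action} and to multipliers in Section~\ref{multsec}.
An estimate for interpolation determinants is deferred to the Appendix.

\section{Recollections and mathematical setting}\label{setting}

We begin with two known results. The first is from \cite{FM}, except for its
last claim, which is from \cite{BLS}.

\begin{fact}\label{normal}
 Every CR element is conjugate in\/ $\cG$ to a product\/
 $f=f_m\circ\dots\circ f_1$ of maps
 \[
    f_k(x,y)\;=\;\bigl(y,\;p_k(y)-\delta_k x\bigr),
 \]
 with\/ $\delta_k\ne0$ and\/ $p_k$ monic of degree\/ $d_k\ge2$. One has\/
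 $d=d_1\cdots d_m$ and\/ $\deg(f^j)=d^{|j|}$. The set\/ $F_n(f)$ consists of\/
 $d^n$ points, counted with multiplicity, and\/ $d^n-o(d^n)$ of them are
 saddles, hence simple. \qed
\end{fact}

The group $\widehat\cR(f)=\bigcup_{n\ge1}\cR(f^n)$ preserves the axis of $f$ in
the tree of the amalgamated product. Lamy's description of the stabiliser of
an axis \cite{Lamy} gives

\begin{fact}\label{finite}
 For a CR element\/ $f$, the index of\/ $\langle f\rangle$ in\/
 $\widehat\cR(f)$ is finite. \qed
\end{fact}

\begin{lemma}\label{prime}
 Let\/ $g$ be a CR element and\/ $n$ a sufficiently large prime. If\/
 $f'\in\cG$ satisfies\/ $(f')^n=g^{\eps n}$ with\/ $\eps=\pm1$, then\/
 $f'=g^{\eps}$.
\end{lemma}
\begin{proof}
Clearly, $f'\in\widehat\cR(g)$. By Fact~\ref{finite}, $\langle g\rangle$
contains a normal subgroup of $\widehat\cR(g)$ of finite index. For a large
prime $n$, taking $n$-th powers is injective on the quotient. So,
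$f'\in\langle g\rangle$, and the claim follows.
\end{proof}

Until the end of Section~\ref{coinc}, CR elements are taken in the form of
Fact~\ref{normal}. Extend $p_k$, $d_k$ and $\delta_k$ periodically to all
$k\in\ZZ$, and define polynomials $x_k$ by $x_0=x$, $x_1=y$ and
\begin{equation}\label{rec}
    p_k(x_k)\;=\;x_{k+1}+\delta_k\,x_{k-1},\qquad k\in\ZZ.
\end{equation}
Then $x_k\circ f=x_{k+m}$. A \emph{standard monomial} is a finite product
$\prod_k x_k^{e_k}$ with $0\le e_k<d_k$; compare \cite{Bousch} for the
quadratic case. Composition with $f$ permutes the standard monomials. Put
$L(D)=2+2\log_2D$.

\begin{lemma}\label{basis}
 The standard monomials of degree at most\/ $D$ form a basis of the polynomials
 of degree at most\/ $D$, and they only involve the\/ $x_k$ with\/
 $|k|\le L(D)/2$. Moreover, the following holds for\/ $|j|>L(D)$.
\begin{enumerate}
\item No non-constant polynomial\/ $Q$ satisfies both\/ $\deg Q\le D$ and\/
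  $\deg(Q\circ f^j)\le D$.
\item If\/ $R\ne0$ is a polynomial on\/ $\CC^2\times\CC^2$ of degree at most\/
  $D$, then\/ $R(z,f^jz)\not\equiv0$.
\end{enumerate}
 In particular, no non-trivial power of\/ $f$ preserves an algebraic curve or a
 non-constant polynomial.
\end{lemma}
\begin{proof}
The top homogeneous part of $x_k$ is a non-zero multiple of
$y^{d_1\cdots d_{k-1}}$ for $k\ge1$, and of $x^{d_0d_{-1}\cdots d_{k+1}}$ for
$k\le0$. By expansion of integers in a mixed radix, each $x^ay^b$ is, up to a
scalar, the top part of exactly one standard monomial. Together with
$\deg x_k\ge2^{|k|-1}$, this gives the first assertion. If $|j|>L(D)$, the
interval $|k|\le L(D)/2$ is disjoint from its translate by $jm$. This implies
(1). It also shows that the products $M\cdot(M'\circ f^j)$, for standard
monomials $M,M'$ of degree at most $D$, are distinct standard monomials, which
implies (2).
\end{proof}

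\begin{lemma}\label{count}
 A curve of degree\/ $D$ contains at most\/ $D\,d^{(n+1)/2}$ points of\/
 $F_n(f)$. If\/ $\deg R\le D$, $|j|\le n/2$ and\/ $R(z,f^jz)\not\equiv0$, at
 most\/ $D\,d^{3n/4+1}$ points of\/ $F_n(f)$ satisfy\/ $R(z,f^jz)=0$.
\end{lemma}
\begin{proof}
The finite set $F_n(f)$ is defined by
$f^{\lceil n/2\rceil}z=f^{-\lfloor n/2\rfloor}z$. These are two equations of
degree at most $d^{(n+1)/2}$, and no irreducible curve satisfies both. The
first claim thus follows from B\'ezout's theorem. For the second, choose $i$
with $|i|,|j-i|\le(|j|+1)/2$ and apply the first claim to the curve
$R(f^{-i}z,f^{j-i}z)=0$.
\end{proof}

\begin{lemma}\label{graph}
 Let\/ $f,g$ be CR elements, and let\/ $Y\subset\CC^2\times\CC^2$ be an
 irreducible algebraic surface that dominates both factors. If\/ $Y$ is
 invariant under\/ $f^n\times g^M$, with\/ $n\ge1$ and\/ $M\in\ZZ$, it is the
 graph of some\/ $h\in\cG$ with\/ $hf^nh^{-1}=g^M$.
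\end{lemma}
\begin{proof}
Consider the largest Zariski open set over which the first projection of $Y$ is
a finite \'etale covering. It is non-empty and $f^n$-invariant. By
Lemma~\ref{basis}, its complement is finite, so it is simply connected. As $Y$
is irreducible, the covering has degree $1$. Thus, $Y$ is the graph of a map
$h$ that is regular outside a finite set, hence polynomial. One has
$hf^n=g^Mh$, and $M\neq0$ because $f^n$ has no invariant polynomials other than
constants. The same argument now applies to the second projection.
\end{proof}

A polynomial is \emph{cohomologous to a constant} if it has the form
$u\circ f-u+c$ with $u\in\CC[x,y]$ and $c\in\CC$. By Lemma~\ref{basis}, this
happens if and only if its coefficients add up to zero along each $f$-orbit of
non-constant standard monomials.

\begin{lemma}\label{footprint}
 If\/ $\varphi$ is not cohomologous to a constant, there is a\/ $c>0$ such
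 that, for large\/ $n$ and every\/ $s\in\CC$, at least\/ $c\,d^n$ points of\/
 $F_n(f)$ satisfy\/ $S_n\varphi\ne s$.
\end{lemma}
\begin{proof}
The coordinate ring $B$ of $F_n(f)$, with multiplicities, is given by the
relations \eqref{rec} with indices modulo $nm$. Fix a monomial order that
refines the total degree in these $nm$ variables. The leading terms $x_k^{d_k}$
of the relations are pairwise coprime, so the $d^n$ standard monomials in
these variables form a basis of $B$.

We may assume that $\varphi$ is a combination of standard monomials from
distinct $f$-orbits. For large $n$, the $n$ translates of the non-constant ones
are all distinct in $B$. Hence, $S_n\varphi-s$ has a leading monomial $M_0$
that involves at most $r$ variables, with $r$ independent of $n$ and $s$. There
are at least $d^{n-r}$ standard monomials $M$ that involve none of these
variables. Reduction by \eqref{rec} only produces smaller monomials, so
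$(S_n\varphi-s)M$ has leading monomial $M_0M$. Multiplication by
$S_n\varphi-s$ therefore has rank at least $d^{n-r}$ on $B$. By
Fact~\ref{normal}, the multiple points contribute only $o(d^n)$ to this rank,
while a simple point contributes only if $S_n\varphi\neq s$ there.
\end{proof}

\section{Averages over field embeddings}\label{averages}

Fix two CR elements $f$ and $g$, and write $\Per(f)$ and $\Per(g)$ for their
sets of periodic points. Let $\cC\subset\CC$ be a finite set that contains the
coefficients of the $p_k$ and the numbers $\delta_k^{\pm1}$, for both maps, as
well as the coefficients of any polynomials that we wish to sum. Put
$K=\QQ(\sqrt{-1},\cC)$, and let $\overline K\subset\CC$ be its algebraic
closure. All periodic points have their coordinates in $\overline K$. From now
on, $C$ and $c$ denote positive constants that may change from line to line.

If $K$ is a number field, we shall simply average over all embeddings of
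$\overline K$ into $\CC$. In general, we use the following device, which is a
simple case of Moriwaki's heights \cite{Mor}. Choose a transcendence basis
$s=(s_1,\dots,s_e)$ of $K$ and a non-zero $\Delta_0\in\ZZ[s]$ such that all
elements of $\Delta_0\,\cC$ are integral over $\ZZ[s]$. Write
\begin{equation}\label{torus}
    s_j\;=\;a_j+\rho\, t_j,
\end{equation}
where $a_j\in\QQ(\sqrt{-1})$ is close to the complex number $s_j$ and $\rho>0$
is a small rational number. We can arrange that the polynomial $\Delta_0$ has
no zero on the closed polydisc with centre $(a_j)$ and radius $\rho$. Let $\cO$
be the integral closure of $\ZZ[t]$ in $\overline K$. A suitable integer
multiple $\Delta\neq0$ of $\Delta_0$ satisfies $\Delta\in\cO$ and
$\Delta\,\cC\subset\cO$.

Let $\Omega$ be the set of embeddings $\tau\colon\overline K\to\CC$ with
$|\tau t_j|=1$ for all $j$. It carries the following probability measure. The
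point $(\tau t_j)$ has the Haar distribution on the torus and, given this
point, the restriction of $\tau$ to any finite extension of $\QQ(t)$ is
uniformly distributed among its finitely many possibilities. We denote the mean
by $\EE$. By construction, $|\tau\Delta|$ is bounded above and away from zero on
$\Omega$, and $\tau\cC$ is uniformly bounded.

\begin{lemma}\label{liouville}
 If\/ $a\ne0$ and\/ $\Delta^Na\in\cO$, with\/ $N\ge1$, then\/
 $\EE\log|\tau a|\ge-CN$. Moreover, $\Delta\,x_k(z)\in\cO$ and\/
 $|\tau x_k(z)|\le C$ for all periodic\/ $z$, all\/ $k\in\ZZ$ and all\/
 $\tau\in\Omega$.
\end{lemma}
\begin{proof}
The norm of $\Delta^Na$ down to $\QQ(t)$ is a non-zero element of $\ZZ[t]$, so
its logarithmic Mahler measure is non-negative. This is the first claim. Next,
multiply \eqref{rec} by $\Delta^{d_k}$. This expresses $(\Delta x_k)^{d_k}$
through terms of lower degree in the $\Delta x_j$, with coefficients in $\cO$.
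The finitely many numbers $\Delta x_k(z)$ thus generate a finite $\cO$-module,
and lie in $\cO$. The upper bound follows from \eqref{rec} at an index where
$|\tau x_k(z)|$ is maximal.
\end{proof}

Let $X$ be $\Per(f)\subset\CC^2$ or $\Per(f)\times\Per(g)\subset\CC^4$, and fix
$\alpha\in(0,1]$. An \emph{observable} $\Phi$ on $X$, of norm at most $A$,
assigns to each $z\in X$ a measurable function $\Phi(z)\colon\Omega\to\CC$ such
that, at every $\tau\in\Omega$,
\[
    |\Phi(z)|\le A\quad\text{and}\quad
    |\Phi(z)-\Phi(z')|\le A\,|\tau z-\tau z'|^{\alpha}.
\]
The basic example is $\tau\mapsto\tau\bigl(\varphi(z)\bigr)$, for a polynomial
$\varphi$ with coefficients in $\cC$. Sums, products and complex conjugates of
observables are observables. By Lemma~\ref{liouville}, $\Phi\circ f^j$ has norm
at most $C^{|j|}A$.

We need a comparison result for nearly extremal interpolation nodes. Let $V_D$
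be the space of polynomials of degree at most $D$ on $\CC^2$ or $\CC^4$, with a
basis $e_1,\dots,e_N$. For an $N$-tuple $Z=(z_1,\dots,z_N)$, put
$\det Z=\det\bigl(e_i(z_j)\bigr)$. If $Z$ lies in a compact set $H$ and
$\det Z\neq0$, its \emph{defect} in $H$ is
\[
    \max_{Z'\in H^N}\log|\det Z'|\;-\;\log|\det Z| ,
\]
which does not depend on the basis. We write $\Av_Z$ for the average over $Z$.

\begin{lemma}\label{fekete}
 Let\/ $D\ge2$, and let\/ $Z,Z'$ have defects\/ $\gamma,\gamma'$ in\/ $H$.
 If\/ $u\colon H\to\CC$ satisfies\/ $|u|\le1$ and\/
 $|u(z)-u(z')|\le|z-z'|^\alpha$, one has
 \[
   |\Av_Z u-\Av_{Z'}u|\;\le\;C D^{-c}
   \Bigl(1+\frac{\gamma+\gamma'}{N\log D}\Bigr),
 \]
 where\/ $C$ and\/ $c$ only depend on\/ $\alpha$ and on the radius of a ball
 about\/ $0$ that contains\/ $H$.
\end{lemma}

The proof is given in the Appendix. We can now state the equidistribution
theorem.

\begin{prop}\label{equi}
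 For every observable\/ $\Phi$ on\/ $X$ of norm at most\/ $A$ and every\/
 $D\ge2$, there is a polynomial\/ $P\ne0$ of degree at most\/ $4D$ such that
 \[
    |\EE\,\Phi(z)-\EE\,\Phi(z')|\;\le\;C A\,D^{-c}
 \]
 for all\/ $z,z'\in X$ with\/ $P(z)P(z')\ne0$. The constants do not depend on\/
 $\Phi$, $A$ or\/ $D$.
\end{prop}
\begin{proof}
As a basis of $V_D$, take the standard monomials of $f$ or, in dimension $4$,
their products with those of $g$. By Lemma~\ref{basis}, each basis element is a
product of at most $C\log D$ factors $x_k$. Let $Z\in X^N$ satisfy
$\det Z\ne0$. Lemma~\ref{liouville} gives
\[
    \EE\log|\tau\det Z|\;\ge\;-CN\log D .
\]
For each $\tau$, the conjugate basis is bounded by $D^C$ on the closure of
$\tau X$. The defect of $\tau Z$ in this closure is thus at most
$CN\log D-\log|\tau\det Z|$, and the mean of this bound is at most $CN\log D$.
Applying Lemma~\ref{fekete} at each $\tau$ and integrating, we find
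\begin{equation}\label{twotuples}
   |\Av_Z\EE\,\Phi-\Av_{Z'}\EE\,\Phi|\;\le\;\eta:=CAD^{-c}
\end{equation}
for any two tuples in $X^N$ with non-zero determinant.

A set that contains no such tuple lies in the zero set of a non-zero element of
$V_D$. If this applies to $X$, we are done. Otherwise, fix one such tuple $Z'$
and put $v=\Av_{Z'}\EE\,\Phi$. By \eqref{twotuples}, it applies to each of the
four subsets of $X$ on which the real or the imaginary part of
$\pm(\EE\,\Phi-v)$ exceeds $\eta$. Let $P$ be the product of the four resulting
polynomials.
\end{proof}

\noindent{\sc Remark}: Over number fields, the qualitative form of
Proposition~\ref{equi} is due to Lee \cite{Lee}, building on Yuan \cite{Yuan}.
For polarised endomorphisms, a quantitative version was proved by Yap
\cite{Yap}. Determinants in bases made from iterates were used by Baker
\cite{Baker} and Looper \cite{Looper}. Lemma~\ref{fekete} is an elementary
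relative of the theorems on Fekete points in \cite{BBW,DMN}; it requires no
regularity of $H$.

\section{Coincidences of orbit sums}\label{coinc}

In this section, $f$ and $g$ have the same dynamical degree $d$. A quantity
that depends on $n$ is called \emph{small} if it is at most $e^{o(n)}$. A set
of points that depends on $n$ is \emph{thin} if it has at most $d^{3n/4+o(n)}$
elements. The union of the orbits through a thin subset of $F_n(f)$ is thin,
and we always discard whole orbits. As finitely many $n$ are irrelevant for
thinness, we assume that $n$ is large.

Write $\Av$ for the average over the set $F_n(f)$. An observable $\Phi$ on
$\Per(f)$ is \emph{non-degenerate} if
\[
   v_n\;:=\;\Av\,\EE\,\bigl|S_n\Phi-\Av S_n\Phi\bigr|^2
   \quad\text{satisfies}\quad \liminf_{n\to\infty}v_n>0 .
\]
Orbit sums of an observable $\Psi$ on $\Per(g)$ are formed with $g$, and
equality of orbit sums means equality as functions on $\Omega$. The first step
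converts one such equality into many algebraic relations.

\begin{prop}\label{rows}
 Let\/ $\Phi$ be a non-degenerate observable on\/ $\Per(f)$, and\/ $\Psi$ an
 observable on\/ $\Per(g)$. There are polynomials\/ $P_n\ne0$ on\/ $\CC^4$, of
 degree\/ $n^{O(1)}$, with the following property. If\/ $z\in F_n(f)$ lies
 outside a thin set, and\/ $w\in F_n(g)$ satisfies\/ $S_n\Phi(z)=S_n\Psi(w)$,
 then
\begin{equation}\label{star}
   \text{for each $i\in\ZZ$, there is a $j\in\ZZ$ with }\;
   P_n(f^iz,g^jw)=0 .
\end{equation}
\end{prop}
\begin{proof}
The observable $\Phi_0=\Phi-\Av\Phi$ has bounded norm, uniformly in $n$. For
$z\in F_n(f)$ and $-n/2<k\le n/2$, put
\[
   a_k(z)=\EE\bigl(\Phi_0(z)\,\overline{\Phi(f^kz)}\bigr),\qquad
   a(z)=\sum_k a_k(z)=\EE\bigl(\Phi_0(z)\,\overline{S_n\Phi(z)}\bigr).
\]
Since $F_n(f)$ and $S_n\Phi$ are $f$-invariant, one has $\Av a=v_n/n$.

We claim that, outside one thin set, each $a_k$ varies by at most $n^{-3}$.
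Apply Proposition~\ref{equi} to the observable $\Phi_0(z)\overline{\Phi(z')}$
on $\Per(f)\times\Per(f)$, with $D$ a sufficiently high power of $n$. This
gives a polynomial $R$ such that $a_k$ varies by at most $n^{-3}$ on the set
where $R(z,f^kz)\ne0$. For $|k|>L(4D)$, the remaining points are controlled by
Lemmas~\ref{basis} and~\ref{count}. For $|k|\le L(4D)=O(\log n)$, the
observable $\Phi_0\cdot\overline{\Phi\circ f^k}$ on $\Per(f)$ has norm
$n^{O(1)}$. So, Proposition~\ref{equi} gives the same bound outside a curve of
degree $n^{O(1)}$, and Lemma~\ref{count} applies again. This proves the claim.

The $a_k$ are uniformly bounded, and a thin set is an exponentially small
fraction of $F_n(f)$. Consequently, outside a thin union of orbits,
\begin{equation}\label{signal}
    a(z)\;=\;v_n/n+O(n^{-2}),\quad\text{hence}\quad |a(z)|\ge c/n .
\end{equation}

Next, put $b(z,w)=\EE\bigl(\Phi_0(z)\overline{\Psi(w)}\bigr)$.
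Proposition~\ref{equi} provides a polynomial $P_n$ of degree $n^{O(1)}$ such
that $b$ varies by at most $n^{-3}$ where $P_n\ne0$. By Lemma~\ref{count},
applied in each factor, $P_n$ vanishes on an exponentially small fraction of
$F_n(f)\times F_n(g)$. The average of $b$ over this product is $0$. So,
$|b|\le2n^{-3}$ wherever $P_n\neq0$.

Finally, $S_n\Phi(z)=S_n\Psi(w)$ implies
$a(f^iz)=\sum_{j=0}^{n-1}b(f^iz,g^jw)$ for every $i$. If \eqref{star} failed
for some $i$, this would give $|a(f^iz)|\le2n^{-2}$, in contradiction to
\eqref{signal}.
\end{proof}

The second step is purely algebraic. The degree of an algebraic set is the sum
of the degrees of all its irreducible components. We use the following standard
properties \cite{Heintz}. The degree of an intersection is at most the product
of the degrees. The degree does not increase under linear projection and
closure. A proper algebraic subset of degree $D$ lies in a hypersurface of
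degree at most $D$. Finally, an automorphism of small degree maps sets of small
degree to sets of small degree.

In particular, consider an algebraic set of small degree together with a
coordinate projection to one of the two planes. The components that do not
dominate this plane project into a curve of small degree. By Lemma~\ref{count},
the orbits that meet this curve form a thin set. After discarding them, we may
\emph{ignore} these components.

\begin{prop}\label{algebra}
 Let\/ $P_n\ne0$ be polynomials on\/ $\CC^4$ of degree\/ $n^{O(1)}$. If\/
 $z\in F_n(f)$ and\/ $w\in F_n(g)$ lie outside suitable thin sets and satisfy\/
 \eqref{star}, then\/ $w=h(z)$ for some\/ $h\in\cG$ with\/
 $hf^nh^{-1}=g^{\pm n}$.
\end{prop}
\begin{proof}
We write $\zeta$ and $\omega$ for variable points of the two planes. All
algebraic sets below are independent of $z$ and $w$.

\smallskip
\emph{Step 1: from the hypersurface to surfaces.} Let $D\ge2$ bound the degree
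of $P_n$, with $D=n^{O(1)}$. Put $\kappa=\lfloor L(D)\rfloor+1$ and
$q=\lceil\sqrt n\,\rceil$. For integers $0\le a<a'\le q$ and $|b|\le q$, define
\[
   W_{a,a',b}\;=\;\bigl\{(\zeta,\omega)\mid
   P_n(f^{a\kappa}\zeta,\omega)=P_n(f^{a'\kappa}\zeta,g^b\omega)=0\bigr\}.
\]
The union of these sets has degree $e^{O(\sqrt n\log n)}$, which is small. For
general $\omega$, the two equations have no common irreducible factor $Q$ as
polynomials in $\zeta$. Otherwise, both $Q\circ f^{-a\kappa}$ and
$Q\circ f^{-a'\kappa}$ would have degree at most $D$, against
Lemma~\ref{basis}. So, every component of $W_{a,a',b}$ that dominates the
$\omega$-plane is a surface. Let $\cY$ be the collection of all components that
dominate both planes, and ignore the others.

Fix $i$. By \eqref{star}, there are $j_0,\dots,j_q$ with
$P_n(f^{i+a\kappa}z,g^{j_a}w)=0$ for $0\le a\le q$. Among $q+1$ residues modulo
$n$, two are at distance at most $q$. Thus, $j_{a'}\equiv j_a+b \pmod n$ for
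some admissible $a,a',b$, and $(f^iz,g^{j_a}w)\in W_{a,a',b}$. We conclude that
there are residues $j(i)$ modulo $n$ and surfaces $Y_i\in\cY$ with
\begin{equation}\label{onY}
    \bigl(f^iz,\,g^{j(i)}w\bigr)\in Y_i .
\end{equation}
We choose them $n$-periodic in $i$, and write $j(i+1)-j(i)\equiv m_i\pmod n$
with $|m_i|\le n/2$.

\smallskip
\emph{Step 2: the jumps $m_i$ are short.} Let $Y$ be the union of the members
of $\cY$, and consider
\[
   T\;=\;\bigl\{(\zeta,\omega,\omega')\mid(\zeta,\omega)\in Y,\;
   (f\zeta,\omega')\in Y\bigr\}.
\]
This set has small degree, and its general fibre over the $\zeta$-plane is
finite. Ignore the components that do not dominate this plane. The others are
surfaces, so a polynomial $R(\omega,\omega')\ne0$ of small degree $D'\ge 1$
vanishes on them. By \eqref{onY}, one has $R(\omega,g^{m_i}\omega)=0$ at
$\omega=g^{j(i)}w$.

By Lemmas~\ref{basis} and~\ref{count}, the points $\omega\in F_n(g)$ with
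$R(\omega,g^{k}\omega)=0$ for some $L(D')<|k|\le n/2$ form a thin set. After
discarding their orbits, we have $|m_i|\le L(D')=o(n)$ for all $i$.

\smallskip
\emph{Step 3: closing up.} Consider all $Y',Y''\in\cY$ and $|k|\le L(D')$ with
$(f\times g^k)(Y')\ne Y''$. The sets $Y'\cap(f\times g^k)^{-1}(Y'')$ have
dimension at most $1$, and their union has small degree. So, we may ignore
them. Then, \eqref{onY} forces
\[
    (f\times g^{m_i})(Y_i)\;=\;Y_{i+1}\quad\text{for all $i$}.
\]
Since $Y_n=Y_0$, the surface $Y_0$ is invariant under $f^n\times g^M$ with
$M=m_0+\dots+m_{n-1}$. By Lemma~\ref{graph}, it is the graph of some
$h_0\in\cG$ with $h_0f^nh_0^{-1}=g^M$. Comparing dynamical degrees gives
$M=\pm n$, and $h=g^{-j(0)}h_0$ has the required properties.
\end{proof}

\begin{theorem}\label{general}
 Let\/ $\Phi$ be a non-degenerate observable on\/ $\Per(f)$, and\/ $\Psi$ an
 observable on\/ $\Per(g)$. For every\/ $z\in F_n(f)$ outside a thin set, and
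 every\/ $w\in F_n(g)$ with\/ $S_n\Phi(z)=S_n\Psi(w)$, there is an\/ $h\in\cG$
 with\/ $hf^nh^{-1}=g^{\pm n}$ and\/ $w=h(z)$. Moreover, the level sets of\/
 $S_n\Phi$ on\/ $F_n(f)$ are thin, uniformly in the level.
\end{theorem}
\begin{proof}
Propositions~\ref{rows} and~\ref{algebra} give the first claim, provided that
$w$ also avoids a thin set $E$. Consider first $g=f$ and $\Psi=\Phi$. By
Fact~\ref{finite}, an orbit of $\cR(f^n)$ in $F_n(f)$ has at most $Cn$ points.
So, there is a thin set outside which $S_n\Phi$ takes each value at most $Cn$
times. This proves the second claim. Returning to general $g$ and $\Psi$, it
also shows that the points $z$ with $S_n\Phi(z)\in S_n\Psi(E)$ form a thin set.
After discarding them, no condition on $w$ remains.
\end{proof}

\begin{theorem}\label{sums}
 Let\/ $f,g\in\cG$ be CR elements with the same dynamical degree\/ $d$. Let\/
 $\varphi,\psi\in\CC[x,y]$, where\/ $\varphi$ is not cohomologous to a constant
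 under\/ $f$. Then, all\/ $z\in F_n(f)$, with at most\/ $d^{3n/4+o(n)}$
 exceptions, have the following property. If\/ $w\in F_n(g)$ and
 \[
    \sum_{j=0}^{n-1}\varphi(f^jz)\;=\;\sum_{j=0}^{n-1}\psi(g^jw),
 \]
 then\/ $w=h(z)$ for some\/ $h\in\cG$ with\/ $hf^nh^{-1}=g^{\pm n}$. Moreover,
 the level sets of\/ $S_n\varphi$ on\/ $F_n(f)$ are thin, uniformly in the
 level.
\end{theorem}
\begin{proof}
Conjugate both maps to the form of Fact~\ref{normal}. Let $\Phi$ and $\Psi$ be
the observables $\tau\mapsto\tau(\varphi(z))$ and $\tau\mapsto\tau(\psi(w))$.
By Theorem~\ref{general}, it suffices to show that $\Phi$ is non-degenerate.
Now, $2v_n$ is the average of $\EE\,|\tau a|^2$, with
$a=S_n\varphi(z)-S_n\varphi(z')$, over all pairs $z,z'\in F_n(f)$. By
Lemma~\ref{footprint}, one has $a\ne0$ for a fraction at least $c$ of these
pairs. By Lemma~\ref{liouville}, $\Delta^Na\in\cO$ with $N$ independent of $n$.
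For $a\neq0$, Jensen's inequality and Lemma~\ref{liouville} thus give
$\EE\,|\tau a|^2\ge\exp(2\,\EE\log|\tau a|)\ge c$.
\end{proof}

\section{The action spectrum}\label{action}

Call $f\in\cG$ \emph{area-preserving} if $\Jac f=1$. With $\theta=x\,\dd y$,
one then has $f^*\theta-\theta=\dd W_f$ for a polynomial $W_f$, the
\emph{generating function}, which is unique up to an additive constant. The
\emph{action} of $z\in F_n(f)$ is $A^f_n(z)=S_nW_f(z)$, and the sequence of
sets $A_n^f(F_n(f))$ is the \emph{action spectrum} of $f$.

\begin{lemma}\label{transform}
 Let\/ $f,g$ be area-preserving CR elements.
\begin{enumerate}
\item If\/ $hf^nh^{-1}=g^{\eps n}$ with\/ $\eps=\pm1$, the function\/
  $A_n^g\circ h-\eps\Jac(h)\,A^f_n$ is constant on\/ $F_n(f)$. If\/
  $hfh^{-1}=g^{\eps}$, the polynomial\/ $W_g\circ h-\eps\Jac(h)\,W_f$ is
  cohomologous to a constant.
\item The polynomial\/ $W_f$ is not cohomologous to a constant.
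\end{enumerate}
\end{lemma}
\begin{proof}
Write $h^*\theta=\Jac(h)\,\theta+\dd u$. If $hf=g^\eps h$, pulling back
$\theta$ by both sides gives
\[
    W_{g^\eps}\circ h\;=\;\Jac(h)\,W_f+u\circ f-u+{\rm const}.
\]
Since $W_{g^{-1}}=-W_g\circ g^{-1}$ up to a constant, this proves the second
claim in (1). The first follows by applying it to $f^n$ and $g^n$, because
$S_nW_f$ is a generating function of $f^n$.

For (2), we may now assume the form of Fact~\ref{normal}. Define $c_0=1$ and
$c_{k-1}=\delta_kc_k$. This sequence is $m$-periodic, as
$\delta_1\cdots\delta_m=\Jac f=1$. Let $U_k$ be a primitive of $p_k$, and put
$\theta_k=c_kx_k\,\dd x_{k+1}$. Then $\theta_0=\theta$ and
$\theta_m=f^*\theta$, while \eqref{rec} gives
$\theta_k-\theta_{k-1}=c_k\,\dd\bigl(x_kx_{k+1}-U_k(x_k)\bigr)$. So,
\[
    W_f\;=\;\sum_{k=1}^mc_k\bigl(x_kx_{k+1}-U_k(x_k)\bigr).
\]
Up to a polynomial in $x_k$ of degree at most $d_k$, the term $U_k(x_k)$ equals
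\[
   \frac{x_k\,p_k(x_k)}{d_k+1}\;=\;\frac{x_kx_{k+1}+\delta_kx_{k-1}x_k}{d_k+1}.
\]
By \eqref{rec}, the omitted polynomial is a combination of standard monomials
in one variable each. The coefficients of $W_f$ along the orbit of $x_0x_1$
therefore add up to $1-\frac1{d_m+1}-\frac1{d_1+1}\ge\frac13$.
\end{proof}

Let $\cR^+(f^n)$ be the subgroup of $\cR(f^n)$ that consists of the symmetries
with Jacobian $1$ and the reversors with Jacobian $-1$. Put
\[
    \nu_n\;=\;\bigl[\cR^+(f^n):\langle f\rangle\bigr].
\]
By Fact~\ref{finite}, these integers are bounded.

\begin{theorem}\label{mult}
 Let\/ $f$ be an area-preserving CR element. For all\/ $z\in F_n(f)$, with at
 most\/ $d^{3n/4+o(n)}$ exceptions, the points of\/ $F_n(f)$ with the same
 action as\/ $z$ are precisely the images of\/ $z$ under\/ $\cR^+(f^n)$, and
 they form exactly\/ $\nu_n$ cycles of length\/ $n$. In particular, the number
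 of distinct actions on\/ $F_n(f)$ is
 \[
     \bigl(1+o(1)\bigr)\,\frac{d^n}{n\,\nu_n}.
 \]
\end{theorem}
\begin{proof}
For $h\in\cR(f^n)$, put $\chi(h)=\eps\Jac(h)$, where $\eps$ is $1$ for a
symmetry and $-1$ for a reversor. By Lemma~\ref{transform},
$A^f_n\circ h=\chi(h)A^f_n+b_h$ on $F_n(f)$, where $\chi(h)$ and the constant
$b_h$ only depend on the coset $h\langle f\rangle$. If $\chi(h)=1$, averaging
over $F_n(f)$ gives $b_h=0$. So, $\cR^+(f^n)$ preserves the action.

Conversely, by Theorem~\ref{sums} and Lemma~\ref{transform}, every point with
the same action as $z$ has the form $h(z)$ with $h\in\cR(f^n)$, unless $z$ lies
in a thin set. If $\chi(h)\ne1$, this forces $A^f_n(z)=b_h/(1-\chi(h))$. By
Fact~\ref{finite}, there is only a bounded number of such values, and their
level sets are thin.

It remains to compute the stabiliser of $z$. Fix representatives
$h_1,\dots,h_r$ of the left cosets of $\langle f\rangle$ in $\widehat\cR(f)$.
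If $z$ is fixed by an element outside $\langle f^n\rangle$, it is fixed by some
$h_if^j\neq1$ with $|j|\le n/2$. Apply Lemma~\ref{count} to a suitable
coordinate $R(z,z')$ of $h_i(z')-z$. It shows that these points form a thin
set. Every other $z$ has exactly $[\cR^+(f^n):\langle f^n\rangle]=n\nu_n$
images, and its images outside a thin set have period $n$. The formula for the
number of actions now follows from Fact~\ref{normal}.
\end{proof}

\begin{coro}\label{berry}
 Let\/ $f$ be an area-preserving CR element whose iterates have no symmetries
 other than the powers of\/ $f$. If\/ $f$ has a reversor with Jacobian\/ $-1$,
 all cycles in\/ $F_n(f)$, up to an exponentially small fraction, share their
 action with exactly one other cycle. Otherwise, they share it with none.
\end{coro}
\begin{proof}
A reversor of $f^n$ normalises $\cS(f^n)=\langle f\rangle$, so it reverses $f$.
Thus, $\nu_n=2$ in the first case and $\nu_n=1$ in the second.
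\end{proof}

\noindent{\sc Example}: The multiplicity can depend on $n$. The map
$f(x,y)=(y,\,y^2-x)$ is reversed by $(x,y)\mapsto(y,x)$. If $\xi$ is a
primitive third root of unity, $(x,y)\mapsto(\xi x,\xi^2y)$ has Jacobian $1$
and commutes with $f^n$ exactly when $n$ is even. So, $\nu_n\ge6$ for even $n$.

\medskip
We now compare two maps.

\begin{theorem}\label{iso}
 For area-preserving CR elements\/ $f$ and\/ $g$, the following statements are
 equivalent.
\begin{enumerate}
\item For suitable generating functions, $A_n^f(F_n(f))=A_n^g(F_n(g))$ for
  all\/ $n$.
\item For suitable generating functions, this holds for infinitely many
  primes\/ $n$.
\item There are\/ $h\in\cG$ and\/ $\eps=\pm1$ with\/ $hfh^{-1}=g^{\eps}$ and\/
  $\Jac h=\eps$.
\end{enumerate}
\end{theorem}
\begin{proof}
(3) $\Longrightarrow$ (1) follows from Lemma~\ref{transform}, and
(1) $\Longrightarrow$ (2) is clear.

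Assume (2). By the count in Theorem~\ref{mult}, $f$ and $g$ have the same
dynamical degree. Let $n$ be one of the given primes. By Theorem~\ref{sums},
every $z\in F_n(f)$ outside a thin set satisfies $A^g_n(hz)=A^f_n(z)$ for some
$h$ with $hf^nh^{-1}=g^{\eps n}$. These conjugacies form one coset of
$\cR(f^n)$, hence a bounded number of cosets $h\langle f\rangle$. For each
coset with $\eps\Jac(h)\ne1$, Lemma~\ref{transform} shows that the equation
confines $z$ to one level set of $A^f_n$, which is thin. For large $n$, there
is thus an $h$ with $\Jac h=\eps$. By Lemma~\ref{prime}, it satisfies
$hfh^{-1}=g^\eps$.
\end{proof}

\noindent{\sc Remark}: The case $\eps=-1$ cannot be omitted. A product as in
Fact~\ref{normal} with degrees $(2,3,4)$ and all $\delta_k=1$ is irreversible,
by the poly-degree criterion of Baake and Roberts \cite[Prop.~8]{BR}. So, $f$
is not conjugate to $hf^{-1}h^{-1}$, although the two maps have the same action
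spectrum when $\Jac h=-1$.

\section{The multiplier spectrum}\label{multsec}

The \emph{multipliers} of $z\in F_n(f)$ are the eigenvalues of the Jacobian
matrix $\dd f^n(z)$. The \emph{multiplier spectrum} lists, for each $n$, these
unordered pairs for all points of $F_n(f)$, with multiplicity. If $z$ is a
saddle with unstable multiplier $\lambda$, its \emph{Lyapunov exponent} is
$\frac1n\log|\lambda|$.

A CR element is \emph{hyperbolic} if its Julia set $J$ is a hyperbolic set. In
this case, $J$ is a mixing basic set, and the periodic points outside $J$ are
finitely many sinks or sources \cite{BS}. The hypothesis on $f$ in the next
theorem is the one used in \cite[Thm.~D]{CD1}.

\begin{theorem}\label{multipliers}
 Let\/ $f$ and\/ $g$ be hyperbolic CR elements, where\/ $f$ has two saddles
 with different Lyapunov exponents.
\begin{enumerate}
\item Let\/ $f$ and\/ $g$ have the same dynamical degree. If\/ $z\in F_n(f)$
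  lies outside a thin set, every\/ $w\in F_n(g)$ with the same multipliers as\/
  $z$ has the form\/ $h(z)$, where\/ $h\in\cG$ and\/ $hf^nh^{-1}=g^{\pm n}$.
\item If\/ $f$ and\/ $g$ have the same multiplier spectrum, then\/ $f$ is
  conjugate in\/ $\cG$ to\/ $g$ or to\/ $g^{-1}$. The second case can only
  occur if\/ $\Jac f=\pm1$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take both maps in the form of Fact~\ref{normal}. For a map of this form with
coefficients close to those of $f$, the basic set $J$ and the sinks or sources
have continuations. These already account for $d^n$ fixed points of the $n$-th
iterate, so they contain all periodic points. The unstable direction $E^u$ is
H\"older continuous on the continuation of $J$, with uniform exponent and
constant. The two saddles persist, and keep different exponents. Apart from the
last point, the same applies to $g$.

Let $f^\tau$ and $g^\tau$ arise by applying $\tau$ to the coefficients, and let
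$U\subset\Omega$ be the set of $\tau$ for which they lie in such neighbourhoods
of $f$ and $g$. The elements of $\cC$ are algebraic functions of
$s_1,\dots,s_e$. Near the given point $s\in\CC^e$, whose coordinates are
algebraically independent, they have a holomorphic branch through their given
values. Choose $a_j$ and $\rho$ in \eqref{torus} so that the torus is close
enough to $s$. This branch then shows that $U$ has positive measure.

For $z\in\Per(f)$, define
\[
   \Phi(z)(\tau)\;=\;\log\bigl\|\dd f^\tau(\tau z)|_{E^u}\bigr\|
\]
if $\tau\in U$ and $\tau z$ is a saddle of $f^\tau$, and $\Phi(z)(\tau)=0$
otherwise. Define $\Psi$ for $g$ in the same way. Both are observables, for a
suitable $\alpha$. At $\tau\in U$, the sum $S_n\Phi(z)$ is the logarithm of the
modulus of the unstable multiplier of $\tau z$ if this point is a saddle, and
$0$ if not. If $z$ and $w$ have the same multipliers, so do $\tau z$ and
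$\tau w$. Hence, $S_n\Phi(z)=S_n\Psi(w)$ on all of $\Omega$.

To see that $\Phi$ is non-degenerate, fix $\tau\in U$. Code the basic set of
$f^\tau$ by a mixing subshift of finite type, in a boundedly finite-to-one way
\cite{Bowen}. This subshift has about $d^n$ sequences of period $n$. Choose two
admissible words of equal length, with the same first symbol and the same last
symbol, that follow the two saddles for a long time. By H\"older continuity,
replacing the first word by the second in a periodic sequence changes the orbit
sum by at least $1$. At least $c\,d^n$ sequences of period $n$ begin with the
first word. So, the variance of $S_n\Phi$ over $F_n(f)$, at this $\tau$, stays
bounded away from $0$ as $n\to\infty$. Fatou's lemma gives $\liminf v_n>0$, and
(1) follows from Theorem~\ref{general}.

Under the assumption of (2), the fixed points show that $f$ and $g$ have the
same dynamical degree and the same Jacobian. Applying (1) to a large prime $n$,
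and then Lemma~\ref{prime}, we find $hfh^{-1}=g^{\pm1}$. The negative sign
implies $(\Jac f)^2=1$.
\end{proof}

\noindent{\sc Remark}: If $\Jac f=1$, the maps $f$ and $f^{-1}$ always have the
same multiplier spectrum. Irreversible maps, such as the one at the end of
Section~\ref{action}, thus show that the uniqueness problem of \cite{CD2} has
to be understood up to inversion. Hyperbolicity was only used to express
multipliers through a non-degenerate observable. We have not been able to do
this for general CR elements.

\section*{Appendix: Interpolation nodes of small defect}

Here, we prove Lemma~\ref{fekete}. As $\det Z\neq0$, no non-zero element of
$V_D$ vanishes on $H$. For a subspace $V'\subset V_D$ with a chosen basis, we
write $\det_{V'}Y$ for the determinant at a tuple $Y$ of $\dim V'$ points, and
$M(V')$ for the maximum of $\log|\det_{V'}|$ over such tuples in $H$.

\begin{lemma}\label{sub}
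 If\/ $Z$ has defect\/ $\gamma$ in\/ $H$, then, for every subspace\/
 $V'\subset V_D$, there is a subtuple\/ $Y$ of\/ $Z$ with\/
 $\log|\det_{V'}Y|\ge M(V')-\gamma-N\log N$.
\end{lemma}
\begin{proof}
The claim does not depend on the basis. Let $Y'$ be a maximising tuple for
$V'$, and use the Lagrange basis that is dual to $Y'$. Its elements are bounded
by $1$ on $H$, by Cramer's rule, and $M(V')=0$. The polynomials in $V_D$ that
vanish on $Y'$ form a complement $V''$ of $V'$. Choose a maximising tuple $Y''$
and a Lagrange basis for $V''$ in the same way. In the combined basis of $V_D$,
the tuple $(Y',Y'')$ has determinant $1$, so $|\det Z|\ge e^{-\gamma}$. On the
other hand, Laplace expansion bounds $|\det Z|$ by $N^N\max_Y|\det_{V'}Y|$,
where $Y$ runs over the subtuples of $Z$.
\end{proof}

\begin{proof}[Proof of Lemma~$\ref{fekete}$]
Let $\ell\ne0$ be a linear form with $|\ell|\le1$ on $H$, let $|t|\le2$, and
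put $k=\lfloor\sqrt D\rfloor$. Consider the subspaces $V'=V_{D-k}$ and
$V''=(\ell-t)^k\,V_{D-k}$ of $V_D$, with corresponding bases. Their codimension
$r$ satisfies $r/N\le CD^{-1/2}$, and
\[
   \log|\det\nolimits_{V''}Y|\;=\;\log|\det\nolimits_{V'}Y|
   +k\sum_{z\in Y}\log|\ell(z)-t| .
\]
Apply Lemma~\ref{sub} to $Z$ and $V'$, and to $Z'$ and $V''$. The resulting
subtuples $Y$ and $Y'$ satisfy
\begin{align*}
   k\sum_{z\in Y}\log|\ell(z)-t|&\;\le\;M(V'')-M(V')+\gamma+N\log N,\\
   k\sum_{z\in Y'}\log|\ell(z)-t|&\;\ge\;M(V'')-M(V')-\gamma'-N\log N .
\end{align*}
Put $G_Z(t)=\Av_Z\log|\ell-t|$ and
$Q_Z(t)=\bigl(\Av_Z\log^2|\ell-t|\bigr)^{1/2}$. We subtract the two
inequalities, and estimate the $r$ omitted terms of each tuple by the
Cauchy--Schwarz inequality. As the roles of $Z$ and $Z'$ can be exchanged, this
gives
\[
   |G_Z(t)-G_{Z'}(t)|\;\le\;\frac{\gamma+\gamma'+2N\log N}{kN}
   +\sqrt{\frac rN}\,\bigl(Q_Z(t)+Q_{Z'}(t)\bigr).
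\]
The integrals of $Q_Z$ and $Q_{Z'}$ over the disc $|t|\le2$ are bounded by an
absolute constant. So, the $L^1$-norm of $G_Z-G_{Z'}$ on this disc is at most
\[
   \eta\;:=\;CD^{-1/4}\Bigl(1+\frac{\gamma+\gamma'}{N\log D}\Bigr).
\]

A smooth function $\beta$ with support in this disc is the logarithmic
potential of $\frac1{2\pi}\nabla^2\beta$. Therefore,
\[
   |\Av_Z(\beta\circ\ell)-\Av_{Z'}(\beta\circ\ell)|
   \;\le\;\|\nabla^2\beta\|_\infty\,\eta .
\]
Choose $\beta$ to agree with $t\mapsto\exp(\sqrt{-1}\,\sigma\re t)$ on the unit
disc, where $\sigma>0$, and let $\ell$ and $\sigma$ vary. It follows that the
two averages of any Fourier mode of frequency $\xi$ differ by at most
$C(1+|\xi|)^2\eta$.

Finally, $u$ extends to a periodic function in at most $8$ real variables, with
a fixed period and with $\alpha$-H\"older norm at most $C$. Its Fej\'er mean of
order $T$ approximates it uniformly within $CT^{-\alpha/2}$. This mean has at
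most $(2T+1)^8$ coefficients, each bounded by $C$. Consequently,
\[
    |\Av_Zu-\Av_{Z'}u|\;\le\;CT^{-\alpha/2}+CT^{10}\eta ,
\]
and the choice $T=\lceil D^{1/100}\rceil$ completes the proof.
\end{proof}

\end{document}
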